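\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{propA}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf COMMUTING SQUARES OF II$_1$ FACTORS AND A GALOIS CRITERION FOR FINITE DEPTH}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

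\begin{abstract}
We prove that for every non-degenerate commuting square $N\subset P,Q\subset M$ of II$_1$ factors of finite index, the subalgebra of $P$ commuting with $N'\cap Q$ has finite depth in $P$. Every irreducible finite depth subfactor arises in this way. Thus an irreducible subfactor comes from a finite quantum groupoid and a coideal subalgebra exactly when it is the fixed algebra of its finite index symmetries. It follows that two complements of an intermediate subfactor have finite depth over their intersection, and that three pairwise complementary subfactors force finite depth. If one side of the square is a maximal subfactor of infinite depth, then the two sides adjacent to it have the same standard invariant.
\end{abstract}

\section{Introduction}

Nikshych and Vainerman \cite{NV1}, \cite{NV2} showed that a II$_1$ subfactor of finite index and finite depth has the form $N\subset N\rtimes I$, where $I$ is a coideal $*$-subalgebra of a finite quantum groupoid. Finite depth subfactors are therefore the ones that have a finite Galois theory. Finite depth, however, is a condition on the whole Jones tower. For fields there is a more direct test: a finite extension is always Galois over the fixed field of its automorphisms, so it is Galois precisely when this fixed field is the ground field. For subfactors, automorphisms are too few for such a test, since they detect only groups.

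We show that the test becomes valid when automorphisms are replaced by commuting squares. Let
\begin{equation}\label{square}
\begin{array}{ccc}
Q&\subset&M\\
\cup&&\cup\\
N&\subset&P
\end{array}
\end{equation}
be a non-degenerate commuting square of II$_1$ factors with $[M:N]<\infty$. The unitaries of $N'\cap Q$ move $P$ inside $M$ and fix $N$ pointwise. Our main result (Theorem~\ref{main}) is that their fixed algebra always has finite depth:
\[
P\cap(N'\cap Q)'\ \subset\ P\qquad\mbox{is a finite depth inclusion.}
\]
No irreducibility, extremality, amenability or finite depth is assumed for any side of the square. Conversely, every irreducible finite depth subfactor is obtained in this way (Theorem~\ref{criterion}).

The earlier results on commuting squares and depth that we know of transfer finite depth from some inclusions to others. Wierzbicki \cite{Wi} proved that $N\subset M$ in (\ref{square}) has finite depth if $N\subset P$ and $P\subset M$ do. Sato \cite{S} proved that of the two subfactors built from a finite-dimensional commuting square, either both have finite depth or neither does. Closer in spirit is the fact that the symmetric enveloping inclusion of a subfactor has finite index exactly when the depth is finite \cite{P2}. That statement concerns one canonical construction, whereas ours concerns all squares.

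Section 2 fixes notation. In Section 3 we consider bimodules over an inclusion $N\subset P$, which are Ocneanu's biunitary connections \cite{O} written without coordinates. Their central vectors determine a canonical intermediate subalgebra $K$, the smallest of the algebras $P\cap(N'\cap Q)'$ (Proposition~\ref{squares}).

Section 4 proves that $K\subset P$ has finite depth. A bimodule over the inclusion defines a random walk on the irreducible $P-P$ bimodules. The commuting square condition makes this walk compatible with taking gradients along the fusion graph, and the central vectors make it strictly contract them (Proposition~\ref{contraction}). The conclusion is then reached by a variant of Ollivier's Bonnet--Myers argument for Markov chains of positive curvature \cite{Ol}. A variant is needed because our walk need not stay in one component of the graph. The converse uses the regular half-braiding, in the form given by Neshveyev and Yamashita \cite{NY}.

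Section 5 contains applications to intermediate subfactors. If $P_1$ and $P_2$ both complete $N\subset Q\subset M$ to a square (\ref{square}), then $P_1\cap P_2\subset P_1$ has finite depth (Theorem~\ref{complements}). Hence a lattice of intermediate subfactors forming such squares can fail to be distributive only in the presence of a finite quantum groupoid (Corollaries~\ref{three} and \ref{distributive}). We do not settle Watatani's question \cite{W} of which finite lattices occur when no commuting square condition is imposed. We also show that if $N\subset P$ is maximal of infinite depth, for example of type $A_\infty$, then $N\subset Q$ and $P\subset M$ have the same standard invariant (Corollary~\ref{rigidity}). In particular, the square is then automatically smooth in the sense of Popa \cite{P1}.

The Appendix treats diagonal subfactors. There the main theorem becomes a finiteness statement for groups, which gives a form of the normal subgroup theorem of Burger and Mozes \cite{BM}.

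\section{Preliminaries}

All factors are of type II$_1$ with separable predual, and all inclusions have finite index. We write $\tau$ for normalized traces, $E_D$ for the trace preserving conditional expectation onto a subalgebra $D$, and $e_D$ for the projection onto $L^2(D)$.

An {\em intermediate subalgebra} of $N\subset P$ is a von Neumann algebra $D$ with $N\subset D\subset P$. It need not be a factor, but its center is finite-dimensional. The projections $e_D$ lie in the finite-dimensional algebra $\End_{N-N}(L^2(P))$, so decreasing chains of intermediate subalgebras terminate.

A {\em bimodule} is a Hilbert bimodule of finite dimension on both sides; see \cite{B2}, \cite{JS}. The notions of left and right bounded vector coincide and do not change on passing to a finite index subfactor. A bounded vector $\xi$ of a $P-P$ bimodule $H$ defines an operator $L_\xi:L^2(P)\to H$, $x\mapsto\xi x$, and $\la\xi,\eta\ra_P=L_\xi^*L_\eta$ belongs to $P$. There is a similar left inner product. We write $W\prec H$ if $W$ is isomorphic to a subbimodule of $H$. We use Frobenius reciprocity freely, including the form
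\[
\Hom_{P-P}(U\otimes_DL^2(P),W)\cong\Hom_{P-D}(U,W).
\]

For an intermediate subalgebra $D$ put
\[
Y_D=L^2(P)\otimes_DL^2(P)\cong L^2(\la P,e_D\ra).
\]
This $P-P$ bimodule is self-conjugate and contains $L^2(P)$. The inclusion $D\subset P$ has {\em finite depth} if only finitely many classes of irreducible bimodules occur in the tensor powers of $Y_D$. When $D$ is a factor this is the usual notion, and it can equally be tested on the powers of the $D-D$ bimodule $L^2(P)$. If $D\subset D_1\subset P$, then $\la P,e_{D_1}\ra\subset\la P,e_D\ra$, so $Y_{D_1}\prec Y_D$. Therefore (cf.\ \cite{B1})
\begin{equation}\label{hereditary}
D\subset P\mbox{ has finite depth}\quad\Longrightarrow\quad D_1\subset P\mbox{ has finite depth}.
\end{equation}

The square of factors (\ref{square}) is {\em commuting} if $E_PE_Q=E_N$, and {\em non-degenerate} if moreover $QP$ is total in $L^2(M)$. For a commuting square, non-degeneracy is equivalent to $[M:Q]=[P:N]$. The basic construction in either direction produces a non-degenerate commuting square again \cite{P1}, \cite{SW}. When (\ref{square}) is a non-degenerate commuting square, we say that $P$ is a {\em complement} of $Q$ in $N\subset M$. This relation is symmetric.

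We shall need amplifications. For a right $N$-module $V$ of finite dimension, let $P^V$ be the factor of all right $P$-linear operators on $V\otimes_NL^2(P)$. Writing $V=pL^2(N)^n$ with a projection $p\in M_n(N)$, we have $P^V=pM_n(P)p$. For an intermediate subalgebra $D$, the algebra $D^V=pM_n(D)p$ consists of the elements of $P^V$ commuting with $1\otimes e_D$. An $N-N$ bimodular map $\psi:P\to P$, applied entrywise, gives an $N^V-N^V$ bimodular map $\psi^V$ on $P^V$. It does not depend on the presentation of $V$, and $\|\psi^V\|\le\|\psi\|_{cb}$. In particular, $E_D^V$ is the trace preserving expectation onto $D^V$, and it is determined by
\begin{equation}\label{jones}
(1\otimes e_D)\,y\,(1\otimes e_D)=E_D^V(y)(1\otimes e_D),\qquad y\in P^V.
\end{equation}

\section{Bimodules over an inclusion}

\begin{definition}
A {\em bimodule over $N\subset P$} is a pair $(H,Z)$, where $H$ is a $P-P$ bimodule and $Z\subset H$ is an $N-N$ subbimodule such that the multiplication maps
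\[
Z\otimes_NL^2(P)\to H,\qquad L^2(P)\otimes_NZ\to H
\]
are unitary.
\end{definition}

Equivalently, both $ZP$ and $PZ$ are total in $H$, and both $P$-valued inner products take values in $N$ on a total set of bounded vectors of $Z$. Such pairs are closed under direct sums, conjugation $(\overline H,\overline Z)$, and tensor products $(H_1\otimes_PH_2,\,Z_1\otimes_NZ_2)$. For the last operation, note that
\[
Z_1\otimes_NZ_2\otimes_NL^2(P)\cong Z_1\otimes_NH_2\cong H_1\otimes_PH_2,
\]
and similarly on the left. We identify $H$ with $Z\otimes_NL^2(P)$, so that the left action becomes a homomorphism
\[
\varphi:P\to P^Z,\qquad\varphi(N)\subset N^Z.
\]
A vector $\xi\in Z$ is {\em central} if $x\xi=\xi x$ for all $x\in N$. We put
\[
\Fix(H,Z)=\{x\in P\mid x\xi=\xi x\mbox{ for all central }\xi\in Z\}.
\]

\begin{example}\label{examples}
(i) The {\em trivial} bimodule is $(L^2(P),L^2(N))$. More generally, $(L^2(P),uL^2(N))$ is a bimodule over $N\subset P$ for every unitary $u\in N'\cap P$. Its fixed algebra is $P\cap\{u\}'$.

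(ii) A non-degenerate commuting square (\ref{square}) gives a bimodule $(L^2(M),L^2(Q))$ over $N\subset P$. Its space of central vectors is $N'\cap Q$, and its fixed algebra is $P\cap(N'\cap Q)'$.
\end{example}

Central vectors are bounded and form a finite-dimensional space. Their $P$-valued inner products lie in $N\cap N'=\mathbb C$. Hence an orthonormal basis $\xi_1,\dots,\xi_m$ of this space gives $N-P$ linear isometries $L_\alpha=L_{\xi_\alpha}$ with orthogonal ranges.

\begin{lemma}\label{channel}
Suppose that $m\ge1$. Each map $x\mapsto L_\alpha^*\varphi(x)L_\alpha$ on $P$ is unital, completely positive, trace preserving and $N-N$ bimodular. The fixed points of the average
\[
\vartheta(x)=\frac1m\sum_\alpha L_\alpha^*\varphi(x)L_\alpha
\]
are exactly the elements of $\Fix(H,Z)$. In particular, $\Fix(H,Z)$ is an intermediate subalgebra.
\end{lemma}

\begin{proof}
Since $H\cong L^2(P)\otimes_NZ$, we have
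\[
\tau(L_\alpha^*\varphi(x)L_\alpha)=(x\xi_\alpha,\xi_\alpha)=(E_N(x)\xi_\alpha,\xi_\alpha)=\tau(x).
\]
The other properties in the first assertion are clear. It follows that $\|x\xi_\alpha\|=\|\xi_\alpha x\|=\|x\|_2$, and so
\[
\frac1m\sum_\alpha\|x\xi_\alpha-\xi_\alpha x\|^2=2\|x\|_2^2-2\,\mathrm{Re}\,\tau(x^*\vartheta(x)).
\]
Thus $\vartheta(x)=x$ implies $x\in\Fix(H,Z)$. Conversely, $x\in\Fix(H,Z)$ gives $\varphi(x)L_\alpha=L_\alpha x$, hence $\vartheta(x)=x$. Finally, $\Fix(H,Z)$ is a weakly closed algebra containing $N$, and it is self-adjoint because $\vartheta$ preserves adjoints.
\end{proof}

\begin{definition}
The {\em fixed subalgebra} $K$ of $N\subset P$ is the intersection of the algebras $\Fix(H,Z)$ over all bimodules over $N\subset P$. We call $(H,Z)$ {\em sufficient} if it has the trivial bimodule as a direct summand and $\Fix(H,Z)=K$.
\end{definition}

The fixed algebra of a direct sum is the intersection of the fixed algebras of the summands. Since decreasing chains of intermediate subalgebras terminate, sufficient bimodules exist.

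The next proposition says that every bimodule over $N\subset P$ is compatible with $K$. Square brackets denote closed linear spans.

\begin{proposition}\label{invariance}
Let $(H,Z)$ be a bimodule over $N\subset P$, and let $D$ be either $N$ or $K$. Then
\begin{enumerate}
\item[(i)] $[DZ]=[ZD]$;
\item[(ii)] $\varphi\circ E_D=E_D^Z\circ\varphi$;
\item[(iii)] $Y_D\otimes_PH\cong H\otimes_PY_D$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Only the case $D=K$ needs proof. Choose bounded vectors $z_1,\dots,z_n\in Z$ forming a right basis over $N$, so that $\sum_iL_{z_i}L_{z_i}^*=1$ on $H$. For $x\in P$ put $x_{ij}=\la z_i,xz_j\ra_P$. Then
\[
xz_j=\sum_iz_ix_{ij},\qquad\overline{z_i}\,x=\sum_jx_{ij}\overline{z_j},
\]
and $x_{ij}\in N$ when $x\in N$. Let $\eta$ be a central vector of an arbitrary bimodule $(H_1,Z_1)$ over $N\subset P$, and put
\[
\zeta=\sum_iz_i\otimes\eta\otimes\overline{z_i}\ \in\ Z\otimes_NZ_1\otimes_N\overline Z\ \subset\ H\otimes_PH_1\otimes_P\overline H.
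\]
For $x\in P$ we have
\[
x\zeta-\zeta x=\sum_{i,j}z_i\otimes(x_{ij}\eta-\eta x_{ij})\otimes\overline{z_j}.
\]
This vanishes for $x\in N$, so $\zeta$ is central. By the definition of $K$, it then vanishes for all $x\in K$.

Let $p=(\la z_i,z_j\ra_P)\in M_n(N)$. The bimodule $H\otimes_PH_1\otimes_P\overline H$ is identified with $pM_n(H_1)p$ by sending $\sum z_i\otimes\gamma_{ij}\otimes\overline{z_j}$ to $p(\gamma_{ij})p$. The entries of $p$ commute with $\eta$, and $p(x_{ij})p=(x_{ij})$. We conclude that $x_{ij}\eta=\eta x_{ij}$ for $x\in K$. As $\eta$ was arbitrary, $x_{ij}\in K$. Thus $KZ\subset[ZK]$. The same argument for $(\overline H,\overline Z)$ gives $ZK\subset[KZ]$.

(ii) Let $e$ be the projection of $H$ onto $[DZ]=[ZD]$. In the picture $H=L^2(P)\otimes_NZ$ it equals $e_D\otimes1$. So $e$ commutes with $\varphi(D)$, and $e\varphi(x)e=\varphi(E_D(x))e$. In the picture $H=Z\otimes_NL^2(P)$ it equals $1\otimes e_D$. Hence $\varphi(D)\subset D^Z$, and the claim follows from (\ref{jones}).

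(iii) The $D-D$ bimodule $Z_D=[ZD]$ satisfies $Z_D\otimes_DL^2(P)\cong H\cong L^2(P)\otimes_DZ_D$ via multiplication. Both sides of (iii) are therefore isomorphic to $L^2(P)\otimes_DZ_D\otimes_DL^2(P)$.
\end{proof}

\begin{proposition}\label{squares}
For every non-degenerate commuting square (\ref{square}) we have $K\subset P\cap(N'\cap Q)'$. For every non-zero bimodule $(H,Z)$ over $N\subset P$, the square
\begin{equation}\label{ampsquare}
\begin{array}{ccc}
N^Z&\subset&P^Z\\
\cup&&\cup\\
\varphi(N)&\subset&\varphi(P)
\end{array}
\end{equation}
is commuting and non-degenerate. If $(H,Z)$ is sufficient, then $K=P\cap(N'\cap Q)'$ for this square.
\end{proposition}

\begin{proof}
The first claim is Example~\ref{examples}(ii). The square (\ref{ampsquare}) has finite index because $H$ has finite dimension on both sides, and it commutes by Proposition~\ref{invariance}(ii). The algebra $P^Z$ is spanned by the operators $L_{zx}L_{z'}^*$ with $x\in P$ and bounded $z,z'\in Z$. Expanding $zx=\sum x_iw_i$ in a left basis $\{w_i\}$ of $Z$ gives
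\[
L_{zx}L_{z'}^*=\sum_i\varphi(x_i)L_{w_i}L_{z'}^*\in\operatorname{span}\varphi(P)N^Z,
\]
which proves non-degeneracy.

Suppose that $(H,Z)$ is sufficient, and take for $\xi_1$ the vector $1$ of the trivial summand. The operators $L_\alpha L_1^*$ belong to $\varphi(N)'\cap N^Z$. If $\varphi(x)$ commutes with them, then evaluation at $\xi_1$ gives $x\xi_\alpha=\xi_\alpha x$ for all $\alpha$. Hence $x\in K$.
\end{proof}

\section{A criterion for finite depth}

Let $N\subset P$ be any finite index subfactor, with fixed subalgebra $K$. We fix a sufficient bimodule $(H,Z)$ and an orthonormal basis $\xi_1,\dots,\xi_m$ of its central vectors, where $\xi_1$ is the vector $1$ of the trivial summand.

Let $\Phi=\varphi^{-1}\circ E_{\varphi(P)}:P^Z\to P$. This is the adjoint of $\varphi$ with respect to the normalized traces. Taking adjoints in Proposition~\ref{invariance}(ii), we get
\begin{equation}\label{PhiE}
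E_K\circ\Phi=\Phi\circ E_K^Z.
\end{equation}
Put $c=m/\dim(H_P)$, so that $0<c\le1$, and define $\theta:P\to P$ by
\begin{equation}\label{theta}
\sum_\alpha\Phi(L_\alpha xL_\alpha^*)=c\,\theta(x).
\end{equation}

\begin{lemma}\label{ergodic}
The map $\theta$ is unital, completely positive and $N-N$ bimodular, and $\|\theta^n-E_K\|_{cb}\to0$.
\end{lemma}

\begin{proof}
Complete positivity and bimodularity are clear from (\ref{theta}). For $x,y\in P$,
\[
\tau(\Phi(L_\alpha xL_\alpha^*)y)=\tau(L_\alpha xL_\alpha^*\varphi(y))=\dim(H_P)^{-1}\,\tau(xL_\alpha^*\varphi(y)L_\alpha).
\]
Thus $\theta$ is the adjoint of the map $\vartheta$ of Lemma~\ref{channel}. It is unital since $\vartheta$ preserves the trace.

Regard $\vartheta$ as an element of the finite-dimensional algebra $\End_{N-N}(L^2(P))$. It is an average of contractions, one of which is the identity. So its only eigenvalue of modulus one is $1$, and its powers converge to the orthogonal projection onto its fixed vectors. This limit is a polynomial in $\vartheta$. It therefore maps $P$ into the fixed points of $\vartheta$ in $P$, which form $K$. Hence the limit is $e_K$, and taking adjoints gives $\theta^n\to e_K$. The maps $\theta^n$ and $E_K$ lie in a finite-dimensional space of completely bounded maps, so the convergence holds in the completely bounded norm.
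\end{proof}

For a $P-N$ bimodule $V$ put
\[
\mathcal A(V)=\End_{P-P}(V\otimes_NL^2(P)).
\]
The left action of $P$ on $V$ takes values in $N^V$, and $\mathcal A(V)$ is its relative commutant in $P^V$.

\begin{definition}
A {\em field} is a family $g=(g_V)$ of elements $g_V\in\mathcal A(V)$, indexed by the $P-N$ bimodules, such that $(s\otimes1)g_V=g_{V'}(s\otimes1)$ for every bimodule map $s:V\to V'$. We put $\|g\|=\sup_V\|g_V\|\in[0,\infty]$.
\end{definition}

A field is determined by its values on representatives of the irreducible bimodules, and the bounded fields form a unital $C^*$-algebra. Amplifications of $N-N$ bimodular maps preserve $\mathcal A(V)$ and the naturality condition, because $s$ is given by a matrix over $N$. So we have operators on fields
\[
(Eg)_V=E_K^V(g_V),\qquad(\Theta g)_V=\theta^V(g_V).
\]

To define a third operator, we use the identifications
\begin{equation}\label{ident}
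(V\otimes_NZ)\otimes_NL^2(P)=V\otimes_NH=(V\otimes_NL^2(P))\otimes_PH.
\end{equation}
If $V=pL^2(N)^n$ as a right module, then $P^{V\otimes Z}=\varphi(p)M_n(P^Z)\varphi(p)$. The embedding $\varphi_V:P^V\to P^{V\otimes Z}$, $y\mapsto y\otimes1_H$, is $\varphi$ applied entrywise. Let $\Phi_V:P^{V\otimes Z}\to P^V$ be $\Phi$ applied entrywise. It is unital, completely positive and trace preserving, and
\[
\Phi_V(\varphi_V(y_1)\,y\,\varphi_V(y_2))=y_1\Phi_V(y)y_2.
\]
Since $\varphi_V$ intertwines the left actions of $P$, the map $\Phi_V$ sends $\mathcal A(V\otimes_NZ)$ to $\mathcal A(V)$. The formula
\[
(Tg)_V=\Phi_V(g_{V\otimes Z})
\]
therefore defines an operator on fields. Applying (\ref{PhiE}) entrywise gives
\begin{equation}\label{TE}
ET=TE.
\end{equation}

\begin{proposition}\label{contraction}
There is $k\ge1$ such that $\|T^kg\|\le\frac14\|g\|$ for every bounded field $g$ with $Eg=0$.
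\end{proposition}

\begin{proof}
The maps $s_\alpha:V\to V\otimes_NZ$, $v\mapsto v\otimes\xi_\alpha$, are isometric bimodule maps with orthogonal ranges. In coordinates, $s_\alpha\otimes1$ acts as $L_\alpha$ on each entry. Put $q=1-\sum_\alpha s_\alpha s_\alpha^*\otimes1$. Naturality with respect to $s_\alpha$ and $s_\alpha^*$ gives, for every field $g$,
\[
g_{V\otimes Z}=\sum_\alpha(s_\alpha\otimes1)g_V(s_\alpha\otimes1)^*+q\,g_{V\otimes Z}\,q.
\]
Applying $\Phi_V$ and using (\ref{theta}), we obtain
\[
T=c\,\Theta+S,\qquad(Sg)_V=\Phi_V(q\,g_{V\otimes Z}\,q).
\]
On the $C^*$-algebra of bounded fields, $T$, $\Theta$ and $S$ are completely positive, and the first two are unital. Hence $T^n-c^n\Theta^n$ is completely positive and sends $1$ to $1-c^n$. Its norm is therefore $1-c^n$.

By Lemma~\ref{ergodic} we can choose $n$ with $\|\theta^n-E_K\|_{cb}\le\frac12$. If $Eg=0$, then
\[
\|T^ng\|\le c^n\|(\Theta^n-E)g\|+(1-c^n)\|g\|\le\Bigl(1-\frac{c^n}2\Bigr)\|g\|.
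\]
By (\ref{TE}) we also have $ET^ng=0$, so this estimate can be iterated.
\end{proof}

We now translate this into a statement about a graph. Write $Y=Y_K$, and let $\Irr$ be the set of classes of all irreducible $P-P$ bimodules. Call $W$ and $W'$ {\em adjacent} if
\[
W'\prec W\otimes_PY=W\otimes_KL^2(P).
\]
This defines a locally finite undirected graph on $\Irr$. Since $L^2(P)\prec Y$, we have $\dist(W,W')\le r$ if and only if $W'\prec W\otimes_PY^{\otimes r}$. Finite depth of $K\subset P$ means that the component of $L^2(P)$ is finite.

For $f:\Irr\to\mathbb R$, let $\Lip(f)$ be the supremum of $|f(W)-f(W')|$ over adjacent pairs. For a $P-P$ bimodule $G$, let $f_G$ be the central endomorphism of $G$ that acts by $f(W)$ on the $W$-isotypic component. We define a field $\widehat f$ and a function $\Pi f$ by
\[
\widehat f_V=f_{V\otimes_NL^2(P)},\qquad(\Pi f)(W)=\tau(f_{W\otimes_PH}),
\]
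where $\tau$ is the normalized trace on the commutant of the right action. Thus $(\Pi^kf)(W)$ is a convex combination of the values of $f$ on the irreducible summands of $W\otimes_PH^{\otimes k}$.

\begin{lemma}\label{gradient}
For every $f:\Irr\to\mathbb R$,
\begin{enumerate}
\item[(i)] $T\widehat f=\widehat{\Pi f}$;
\item[(ii)] $\frac12\Lip(f)\le\|\widehat f-E\widehat f\,\|\le\Lip(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The element $\widehat f_{V\otimes Z}$ commutes with $\varphi_V(\mathcal A(V))$, so $(T\widehat f)_V$ is central in $\mathcal A(V)$. Let $e\in\mathcal A(V)$ be a minimal projection with range $W$. Under (\ref{ident}) the range of $\varphi_V(e)$ is $W\otimes_PH$. Hence
\[
\tau\bigl(e\,(T\widehat f)_V\bigr)=\tau\bigl(\varphi_V(e)\widehat f_{V\otimes Z}\bigr)=\tau(e)\,(\Pi f)(W).
\]

(ii) The algebra $\mathcal B(V)=\mathcal A(V)\cap K^V$ is $\End_{P-K}(V\otimes_NL^2(K))$, and $E_K^V$ restricts to a conditional expectation of $\mathcal A(V)$ onto it. Both $\widehat f_V$ and $(E\widehat f)_V$ commute with $\mathcal B(V)$.

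A minimal projection $e\in\mathcal B(V)$ corresponds to an irreducible $P-K$ bimodule $U\subset V\otimes_NL^2(K)$, and its range in $V\otimes_NL^2(P)$ is $U\otimes_KL^2(P)$. Let $\Sigma_U\subset\Irr$ be the set of summands of this range. By minimality and positivity,
\[
e(E\widehat f)_V=E_K^V(e\widehat f_V)=\mu e,\qquad\min_{\Sigma_U}f\le\mu\le\max_{\Sigma_U}f.
\]
The norm of $e(\widehat f-E\widehat f)_V$ is $\max_{\Sigma_U}|f-\mu|$. It lies between half the oscillation of $f$ on $\Sigma_U$ and the full oscillation.

Every irreducible $P-K$ bimodule $U$ occurs in this way, since $U\prec U\otimes_NL^2(K)$. By Frobenius reciprocity, $W\in\Sigma_U$ if and only if $U$ occurs in the restriction of $W$. So two vertices are adjacent exactly when they belong to a common set $\Sigma_U$. Taking the supremum over $V$ and $e$ proves the claim.
\end{proof}

\begin{theorem}\label{main}
For every finite index inclusion $N\subset P$ of II$_1$ factors, the fixed subalgebra $K$ has finite depth in $P$. Consequently, for every non-degenerate commuting square (\ref{square}) of finite index, the inclusion $P\cap(N'\cap Q)'\subset P$ has finite depth.
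\end{theorem}

\begin{proof}
Take $k$ from Proposition~\ref{contraction}. By Lemma~\ref{gradient} and (\ref{TE}), every $f$ with $\Lip(f)<\infty$ satisfies
\begin{equation}\label{half}
\Lip(\Pi^kf)\le2\|T^k(\widehat f-E\widehat f)\|\le\tfrac12\Lip(f).
\end{equation}

Put $G=H^{\otimes k}$; all tensor products in this proof are over $P$. By Proposition~\ref{invariance}(iii), both $G$ and $\overline G$ commute with $Y$ up to isomorphism. Let $\mathcal C$ be the component of $L^2(P)$, and write $|W|=\dist(L^2(P),W)$ for $W\in\mathcal C$. Since $G\otimes\overline G$ has finitely many summands, one of which is $L^2(P)$, we can set
\[
C=\max\{|W|\mid W\in\mathcal C,\ W\prec G\otimes\overline G\}<\infty.
\]
Let $f(W)$ be the distance from $W$ to the set of irreducible summands of $G$ when this distance is finite, and let $f(W)=0$ otherwise. Then $\Lip(f)\le1$ and $(\Pi^kf)(L^2(P))=0$. By (\ref{half}),
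\begin{equation}\label{upper}
(\Pi^kf)(W)\le\tfrac12|W|,\qquad W\in\mathcal C.
\end{equation}

For a lower bound, let $W\in\mathcal C$ and let $W_1$ be an irreducible summand of $W\otimes G$. Then
\[
W_1\prec Y^{\otimes|W|}\otimes G\cong G\otimes Y^{\otimes|W|}.
\]
So $W_1$ is at finite distance from the summands of $G$, and $W_1\prec G\otimes Y^{\otimes r}$ with $r=f(W_1)$. By Frobenius reciprocity,
\[
W\prec W_1\otimes\overline G\prec G\otimes Y^{\otimes r}\otimes\overline G\cong G\otimes\overline G\otimes Y^{\otimes r}.
\]
Thus $W$ is within distance $r$ of a summand of $G\otimes\overline G$. That summand lies in $\mathcal C$ because $W$ does, so $|W|\le C+f(W_1)$. Averaging over $W_1$ gives
\[
(\Pi^kf)(W)\ge|W|-C.
\]
Together with (\ref{upper}), this shows that $|W|\le2C$ on $\mathcal C$. As the graph is locally finite, $\mathcal C$ is finite.

The second assertion follows from Proposition~\ref{squares} and (\ref{hereditary}).
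\end{proof}

\begin{corollary}
If $N\subset P$ is irreducible, then $K\subset P$ is isomorphic to $K\subset K\rtimes I$ for a left coideal $*$-subalgebra $I$ of a finite quantum groupoid acting on $K$.
\end{corollary}

\begin{proof}
In this case $K$ is a factor, and (\cite{NV2}, Corollary 4.2 and Theorem 4.3) applies to the finite depth subfactor $K\subset P$.
\end{proof}

\begin{theorem}\label{criterion}
For an irreducible subfactor $N\subset P$ of finite index, the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $N\subset P$ has finite depth;
\item[(ii)] some bimodule $(H,Z)$ over $N\subset P$ has a central unit vector $\xi$ with $L_\xi^*\varphi(x)L_\xi=E_N(x)$ for all $x\in P$;
\item[(iii)] $K=N$;
\item[(iv)] there is a non-degenerate commuting square (\ref{square}) of finite index with $P\cap(N'\cap Q)'=N$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (ii) holds and $x\xi=\xi x$, then $x=L_\xi^*\varphi(x)L_\xi\in N$, which gives (iii). Proposition~\ref{squares} shows that (iii) implies (iv), and Theorem~\ref{main} shows that (iv) implies (i).

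Assume (i). Let $U_0=L^2(N),U_1,\dots,U_r$ represent the irreducible objects of the tensor category of $N-N$ bimodules generated by $X=L^2(P)$. Put $Z=\bigoplus_sU_s\otimes\overline{U_s}$, with tensor products over $N$. By (\cite{NY}, Section 3.2), there are unitaries $\sigma_U:U\otimes Z\to Z\otimes U$, natural in the object $U$ of this category, with the following properties:
\begin{enumerate}
\item[(a)] $\sigma_{U\otimes U'}=(\sigma_U\otimes1)(1\otimes\sigma_{U'})$, and hence $\sigma_{U_0}=\id$;
\item[(b)] the component $U\otimes U_s\otimes\overline{U_s}\to U_t\otimes\overline{U_t}\otimes U$ of $\sigma_U$ vanishes unless $U_t\prec U\otimes U_s$.
\end{enumerate}

Let $H=Z\otimes X$ with its right action of $P$, and transport the left action of $P$ from $X\otimes Z$ to $H$ by $\sigma_X$. If $\mu:X\otimes X\to X$ is the multiplication, then naturality and (a) give
\[
\sigma_X(\mu\otimes1)(1\otimes\sigma_X^*)=(1\otimes\mu)(\sigma_X\otimes1).
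\]
The left side describes the left action on $H$. The right side shows, by associativity of $\mu$, that it commutes with the right action. Naturality for $L^2(N)\subset X$ gives $\sigma_X(1\otimes z)=z\otimes1$ for $z\in Z$. So $(H,Z)$ is a bimodule over $N\subset P$.

Let $\xi$ be the vector $1$ in $U_0\otimes\overline{U_0}=L^2(N)$. The map $x\mapsto L_\xi^*(x\xi)$ on $X$ is the component of $\sigma_X$ with $s=t=0$. It is the identity on $L^2(N)$. By (b) and naturality, it vanishes on every non-trivial irreducible subbimodule of $X$. Since $N'\cap P=\mathbb C$, the trivial bimodule occurs in $X$ only once. So this map is $E_N$, and (ii) holds.
\end{proof}

\begin{remark}
The half-braiding of \cite{NY} exists also in infinite depth, with $Z$ an infinite direct sum. Condition (ii) can therefore always be met if bimodules of infinite dimension are allowed. Theorem~\ref{main} shows that in infinite depth no bimodule of finite dimension meets it, whether or not it comes from a half-braiding and whether or not it belongs to the category generated by $N\subset P$.
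\end{remark}

\section{Complements and lattices of intermediate subfactors}

\begin{theorem}\label{complements}
Let $N\subset Q\subset M$ be II$_1$ factors with $[M:N]<\infty$, and let $P_1,\dots,P_r$ be complements of $Q$ in $N\subset M$. Then
\[
P_1\cap\dots\cap P_r\ \subset\ P_1
\]
has finite depth. Conversely, every irreducible finite depth subfactor is isomorphic to $P_1\cap P_2\subset P_1$ for some such $N,Q,M$ and two complements $P_1,P_2$.
\end{theorem}

\begin{proof}
Let $K$ be the fixed subalgebra of $N\subset P_1$. By Theorem~\ref{main} and (\ref{hereditary}), it is enough to show that $K\subset P_i$ for each $i$.

Consider the $P_1-P_1$ bimodule $H=L^2(M)\otimes_{P_i}L^2(M)$, and let $Z$ be the closed span of $Q\otimes Q$ in it. For $q_1,\dots,q_4\in Q$, the two commuting square conditions give
\[
\la q_1\otimes q_2,\,q_3\otimes q_4\ra_{P_1}=E_{P_1}\bigl(q_2^*E_{P_i}(q_1^*q_3)q_4\bigr)\in E_{P_1}(Q)=N.
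\]
By non-degeneracy, $[ZP_1]=[Q\otimes M]=[QP_i\otimes M]=H$. The same statements hold on the left, so $(H,Z)$ is a bimodule over $N\subset P_1$. The vector $\xi=1\otimes1$ is central, and
\[
\|x\xi-\xi x\|^2=2\|x\|_2^2-2\|E_{P_i}(x)\|_2^2,\qquad x\in P_1.
\]
Hence $K\subset P_i$.

For the converse, let $N\subset P$ be irreducible of finite depth. Take a bimodule with a vector $\xi$ as in Theorem~\ref{criterion}(ii), add a trivial summand with vector $\xi_1=1$, and call the sum $(H,Z)$. In the square (\ref{ampsquare}) put $Q=N^Z$, $M=P^Z$ and $P_1=\varphi(P)$. The operator
\[
u=L_{\xi_1}L_\xi^*+L_\xi L_{\xi_1}^*+1-L_\xi L_\xi^*-L_{\xi_1}L_{\xi_1}^*
\]
is a unitary in $\varphi(N)'\cap Q$, so $P_2=uP_1u^*$ is another complement of $Q$. If $\varphi(y)=u\varphi(x)u^*$, then
\[
y=L_{\xi_1}^*\varphi(y)L_{\xi_1}=L_\xi^*\varphi(x)L_\xi=E_N(x).
\]
Therefore $P_1\cap P_2=\varphi(N)$.
\end{proof}

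Two complementary subfactors put no restriction on depth, as tensor products show. Three of them do.

\begin{corollary}\label{three}
If a finite index inclusion $N\subset M$ has three intermediate subfactors that are pairwise complements of one another, then $N\subset M$ has finite depth.
\end{corollary}

\begin{proof}
Call them $P_1,P_2,P_3$. The first two are complements of the third, and $P_1\cap P_2=N$. So $N\subset P_1$ and $N\subset P_2$ have finite depth. The $N-N$ bimodules $X_i=L^2(P_i)$ satisfy $X_1\otimes_NX_2\cong L^2(M)\cong X_2\otimes_NX_1$. Hence $L^2(M)^{\otimes n}\cong X_1^{\otimes n}\otimes_NX_2^{\otimes n}$, and only finitely many irreducible bimodules occur in these powers (cf.\ \cite{Wi}).
\end{proof}

\begin{corollary}\label{distributive}
Let $N\subset M$ be irreducible of finite index. Let $\mathcal L$ be a sublattice of its lattice of intermediate subfactors in which any two members $P,Q$ are complements in $P\wedge Q\subset P\vee Q$. If every proper inclusion between members of $\mathcal L$ has infinite depth, then $\mathcal L$ is distributive.
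\end{corollary}

\begin{proof}
A non-distributive lattice contains a pentagon or a diamond. It thus contains elements $Q$ and $P_1\ne P_2$ with $Q\wedge P_1=Q\wedge P_2$ and $Q\vee P_1=Q\vee P_2$. By Theorem~\ref{complements}, $P_1\cap P_2$ has finite depth in both $P_1$ and $P_2$. At least one of these inclusions is proper.
\end{proof}

Call $N\subset P$ {\em maximal} if its only intermediate subalgebras are $N$ and $P$. For instance, every subfactor with principal graph $A_\infty$ is maximal and has infinite depth.

Given a non-degenerate commuting square (\ref{square}), let $P\subset M\subset M_1\subset\cdots$ be the Jones tower, and let $Q_n\subset M_n$ be generated by $Q$ and the first $n$ Jones projections. Then $N\subset Q\subset Q_1\subset\cdots$ is the Jones tower of $N\subset Q$, and $Q_n$ is a complement of $P$ in $N\subset M_n$ \cite{P1}. We put $Q_0=Q$ and $M_0=M$.

\begin{corollary}\label{rigidity}
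Suppose that in a non-degenerate commuting square (\ref{square}) of finite index, $N\subset P$ is maximal and has infinite depth. Then $P$ is the only complement of $Q$ in $N\subset M$, and
\[
N'\cap Q_n=P'\cap M_n,\qquad Q'\cap Q_n=M'\cap M_n\qquad(n\ge0).
\]
In particular, $N\subset Q$ and $P\subset M$ have the same standard invariant.
\end{corollary}

\begin{proof}
The only intermediate subalgebra of $N\subset P$ having finite depth in $P$ is $P$ itself. So Theorem~\ref{complements} gives the uniqueness of the complement, and Theorem~\ref{main} gives $N'\cap Q_n\subset P'\cap M_n$.

For the opposite inclusion, let $e$ be the Jones projection of $Q_n\subset M_n$. Then $\la P,e\ra$ is the basic construction of $N\subset P$, and it is a complement of $M_n$ in $P\subset\la M_n,e\ra$. The dual subfactor $P\subset\la P,e\ra$ is again maximal of infinite depth. By Theorem~\ref{main}, $P'\cap M_n$ commutes with $\la P,e\ra$. Hence $P'\cap M_n\subset\{e\}'\cap M_n=Q_n$, which proves the first equality. The second follows by intersecting with $Q'$, since $P$ and $Q$ generate $M$.
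\end{proof}

\section*{Appendix: Diagonal subfactors and groups}

Let $\Gamma$ be a countable group, and let $A$ and $B$ be finite non-empty sets equipped with maps to $\Gamma$, which we omit from the notation. Suppose we are given a set $\mathcal R$ of {\em squares}
\[
(b,a,a',b')\in B\times A\times A\times B,\qquad ba=a'b'\ \mbox{ in }\Gamma,
\]
such that each of the pairs $(b,a)$, $(a',b')$, $(b,a')$, $(a,b')$ takes each possible value exactly once. By juxtaposing squares we obtain a system with the same properties in which $B$ is replaced by the set of words of a given length in $B$. In particular, each word $\beta$ defines a permutation $a\mapsto a'$ of $A$.

\begin{propA}
If the permutations defined by the words that equal $1$ in $\Gamma$ generate a transitive group on $A$, then the elements $a_1^{-1}a_2$, for $a_1,a_2\in A$, generate a finite subgroup of $\Gamma$.
\end{propA}

\begin{proof}
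Finitely many words suffice for transitivity. Replace $B$ by the set of all words up to a suitable length, including the empty word $\emptyset$, whose squares are $(\emptyset,a,a,\emptyset)$.

Let $\alpha$ be an outer action of $\Gamma$ on the hyperfinite factor $R$, and put $M=R\otimes\End(\mathbb C^{\mathcal R})$. Embed $P=R\otimes\End(\mathbb C^A)$ and $Q=R\otimes\End(\mathbb C^B)$ in $M$ by
\[
x\otimes e_{a_1a_2}\mapsto\sum_{b'}\alpha_{b'}^{-1}(x)\otimes e_{r_1r_2},\qquad
x\otimes e_{b_1b_2}\mapsto\sum_a\alpha_a^{-1}(x)\otimes e_{s_1s_2}.
\]
Here $r_i$ is the square whose last two entries are $(a_i,b')$, and $s_i$ is the square whose first two entries are $(b_i,a)$. The diagonal subfactors $\{\sum_a\alpha_a^{-1}(x)\otimes e_{aa}\}\subset P$ and $\{\sum_b\alpha_b^{-1}(x)\otimes e_{bb}\}\subset Q$ have the same image $N$ in $M$, because $ba=a'b'$.

Since $(a,b')$ determines a square, $E_P(x\otimes e_{b_1b_2})=0$ for $b_1\ne b_2$. Since $(b,a')$ takes each value once and $b'a^{-1}=a'^{-1}b$,
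\[
E_P(x\otimes e_{bb})=\frac1{|B|}\sum_{a'}\alpha_{a'}^{-1}(\alpha_b(x))\otimes e_{a'a'}\in N.
\]
So the square (\ref{square}) commutes. It is non-degenerate because $[M:Q]=|A|^2=[P:N]$.

Let $x$ belong to the fixed subalgebra $K$ of $N\subset P$. By Example~\ref{examples}(i), $x$ commutes with $N'\cap P$, so $x=\sum_ax_a\otimes e_{aa}$. If a word $\beta$ equals $1$ in $\Gamma$, then $1\otimes e_{\beta\emptyset}\in N'\cap Q$, and $x$ commutes with this element too. Comparing the entries of $x$ at the squares $(\beta,a,a',\beta')$ and $(\emptyset,a,a,\emptyset)$ gives $\alpha_{\beta'}^{-1}(x_{a'})=x_a$. As $a=a'\beta'$ in $\Gamma$, this says that $\alpha_{a'}(x_{a'})=\alpha_a(x_a)$. By transitivity, $x\in N$.

Thus $K=N$, and $N\subset P$ has finite depth by Theorem~\ref{main}. Under the Morita equivalence of $P$ and $R$, the summands of $Y_N$ are the bimodules of the automorphisms $\alpha_{a_1^{-1}a_2}$. Since the action is outer, the elements $a_1^{-1}a_2$ generate a finite group.
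\end{proof}

For example, let $\Gamma_0$ act on two locally finite trees so that its action on the vertices of their product is simply transitive. Let $A$ and $B$ be the symmetric sets of elements moving a base vertex to its neighbours in the two directions. The squares of the product form a system as above, and $\Gamma_0=\la A\ra\la B\ra$. Let $\Lambda$ be a normal subgroup whose vertex stabilizers in each of the two trees are transitive on the adjacent edges. Applying the Proposition to $\Gamma_0/\Lambda$ in both directions shows that $\Lambda$ has finite index. This is the conclusion of the normal subgroup theorem of Burger and Mozes \cite{BM}, whose proof shows separately that the quotient is amenable and has property (T).

\end{document}
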